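\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[plainpages=false]{hyperref}
\makeatletter
\renewcommand\@biblabel[1]{}
\makeatother
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}
\newtheorem{rem}[prop]{Remark}

\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\MA}{\operatorname{MA}}
\newcommand{\FS}{\operatorname{FS}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\VV}{\mathbb V}
\newcommand{\mm}{\mathbf m}
\newcommand{\bd}{\bar\delta}
\newcommand{\eps}{\epsilon}

\title{Gibbs stability and K\"ahler-Ricci solitons on Fano varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
To a $\mathbb Q$-Fano variety with a holomorphic vector field we attach explicit measures on its powers, built from determinants of anticanonical sections. We prove that an exponential bound for their masses is equivalent to the existence of a K\"ahler-Ricci soliton, and that the soliton is their large $N$ limit. If the modified K-energy is only bounded below, the same measures give formulas for its infimum and for the weak almost K\"ahler-Ricci solitons of Wang and Zhu. For the zero vector field we obtain Berman's conjectures: K-stability is equivalent to uniform Gibbs stability, and the canonical point processes converge to the K\"ahler-Einstein metric.
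\end{abstract}

\maketitle
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

In [WZ], Wang and Zhu considered a Fano manifold $(M,\omega)$ whose modified K-energy, relative to a holomorphic vector field $X$, is bounded below. The equations
\begin{equation}\label{path}
\Ric(\omega_s)=s\omega_s+(1-s)\omega+L_X\omega_s
\end{equation}
are then solvable for all $0<s<1$. The solutions are weak almost K\"ahler-Ricci solitons, and along a sequence $s\to1$ they converge to a soliton with singularities. Such limits are now known to be $\mathbb Q$-Fano varieties [JWZ], [DS], and the existence of a soliton is equivalent to a weighted form of K-polystability [DS], [HL], [BLXZ]. These results decide when the metrics exist. The purpose of this paper is to give formulas for them in terms of the anticanonical sections of $M$.

For $X=0$ such a formula was conjectured by Berman [B1]. From the Slater determinant of $H^0(M,-kK_M)$ he built a canonical measure on $M^N$, where $N=h^0(M,-kK_M)$. He predicted that a uniform form of its finiteness, called uniform Gibbs stability, characterizes K-stability, and that the resulting random points are distributed according to the K\"ahler-Einstein volume form as $k\to\infty$. He proved the analogue for $K_M>0$, where the determinant has a positive exponent [B2]. In the Fano case the exponent is negative. Fujita [Fu] and Fujita-Odaka [FO] showed that uniform Gibbs stability implies K-stability. Berman obtained a lower bound for the total mass [B4], and proved convergence for log Fano curves, and in higher dimensions conditionally on a zero-free hypothesis [B3]. To our knowledge, the converse implication and the convergence have remained open for general Fano manifolds of dimension at least two.

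We first extend the construction to solitons. Let $M$ be a $\mathbb Q$-Fano variety, that is, a projective variety with klt singularities and $-K_M$ ample. Let $X$ be a holomorphic vector field whose imaginary part generates a compact torus $T$. Fix a smooth $T$-invariant Hermitian metric on $-K_M$ with positive curvature $\omega$, and let $\nu$ be the probability measure with $\Ric(\nu)=\omega$. The potential $\theta$ of $X$, normalized by $\int e^\theta\omega^n=\int\omega^n$, is an affine function $\ell$ of the moment map of $T$. For divisible $k$, decompose $H^0(M,-kK_M)=\bigoplus_\lambda V_{k,\lambda}$ into weight spaces. Make a list of \emph{blocks} $V_b$ in which $V_{k,\lambda}$ is repeated $\lceil ke^{\ell(\lambda/k)}\rceil$ times. If $X=0$, take a single block. Choose a basis $(\sigma^b_a)$ of each block, put $N=\sum_b\dim V_b$, and define on $M^N$
\begin{equation}\label{P}
P_k(x)=\sum_{(I_b)}\prod_b\big|\det(\sigma^b_a(x_i))_{a,\,i\in I_b}\big|^2,
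\qquad Z_k(\gamma)=\int P_k^{-\gamma/k}\,d\nu^N .
\end{equation}
The sum runs over all partitions of $\{1,\dots,N\}$ into sets $I_b$ with $\#I_b=\dim V_b$. A change of bases multiplies $P_k$ by a constant, and we take them $L^2$-orthonormal as in Section 1. When $Z_k(\gamma)<\infty$, the \emph{Gibbs measure} is $P_k^{-\gamma/k}\nu^N/Z_k(\gamma)$. For $X=0$ this is Berman's measure. For toric varieties $P_k$ is a permanent, as in [B5].

Write $\bd(x)=\frac1N\sum_i\delta_{x_i}$. For a probability measure $\mu$ put
\[
F_\gamma(\mu)=\Ent(\mu|\nu)-\gamma E^*(\mu),\qquad
\delta_X=\sup\{\gamma:\ \inf F_\gamma>-\infty\},
\]
where $\Ent$ is the relative entropy and $E^*$ is the weighted pluricomplex energy (\ref{energy}). As a function of $\mu=e^{\theta}\omega^n/\int\omega^n$, with $\omega$ varying in its class, $F_1$ is the modified K-energy up to a constant. Our main results are as follows.

\begin{theo}\label{main1}
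Let $M$ be a $\mathbb Q$-Fano variety and $X$ as above.

(1) If $0<\gamma<\delta_X$, then $Z_k(\gamma)<\infty$ for large $k$ and $\frac1N\log Z_k(\gamma)\to-\inf F_\gamma$. Under the Gibbs measures, $\bd(x)$ satisfies a large deviation principle with speed $N$ and rate function $F_\gamma-\inf F_\gamma$. If $\gamma>\delta_X$, then $\frac1N\log Z_k(\gamma)\to+\infty$.

(2) The infimum of the modified K-energy is
\[
\inf F_1=-\lim_{s\to1^-}\lim_{k\to\infty}\frac1N\log Z_k(s)\in[-\infty,\infty).
\]
If it is finite, then for every $0<s<1$ the solution of (\ref{path}) is
\begin{equation}\label{formula}
\omega_s=\omega-\frac1s\lim_{k\to\infty}\ddb\log\int_{M^{N-1}}P_k(\,\cdot\,,x')^{-s/k}\,d\nu^{N-1}(x'),
\end{equation}
where the normalized potentials converge in $L^1(\nu)$.
\end{theo}

To reach $s=1$ one has to break the symmetry under automorphisms. Following an idea of Andreasson, Berman and Svensson [ABS], we use a moment map. Let $K$ be a maximal compact subgroup of the group $\Aut^0(M,X)$ of automorphisms preserving $X$, and take $\omega$ to be $K$-invariant. Let $\mm_K:M\to\mathfrak k^*$ be the moment map with $\int\mm_K\,d\nu=0$, and set
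\[
\Omega_k=\Big\{x\in M^N:\ \Big|\frac1N\sum_i\mm_K(x_i)\Big|\le N^{-1/3}\Big\}.
\]
A necessary condition for a soliton is the vanishing of the modified Futaki invariant of [TZ2] on $\mathfrak k$, that is, $\int\mm_K\,e^\theta\omega^n=0$.

\begin{theo}\label{main2}
Suppose that $\int\mm_K\,e^\theta\omega^n=0$. Then $M$ admits a K\"ahler-Ricci soliton with vector field $X$ if and only if there are $\gamma>1$ and $C$ such that
\begin{equation}\label{stable}
\int_{\Omega_k}P_k^{-\gamma/k}\,d\nu^N\le e^{CN}\qquad\text{for all large }k.
\end{equation}
In this case, under the normalized restriction of $P_k^{-1/k}\nu^N$ to $\Omega_k$, the measure $\bd(x)$ converges in probability, exponentially fast in $N$, to the weighted volume form of a soliton. The Ricci form of the limit measure is that soliton.
\end{theo}

Since $M$ may be singular, this applies to the limit solitons of [WZ]. For $X=0$, the number $\gamma_k=\sup\{\gamma:Z_k(\gamma)<\infty\}$ is the log canonical threshold on $M^N$ of $\frac1k$ times the zero divisor of the Slater determinant. The variety is \emph{uniformly Gibbs stable} if $\liminf\gamma_k>1$.

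\begin{theo}\label{main3}
Let $X=0$. A $\mathbb Q$-Fano variety is K-stable if and only if it is uniformly Gibbs stable. In this case $\bd(x)$ converges in probability to the normalized K\"ahler-Einstein volume form under the Gibbs measures with $\gamma=1$, and (\ref{formula}) with $s=1$ gives the K\"ahler-Einstein metric. Moreover, for every Fano manifold, $\gamma_k$ converges to the stability threshold $\delta(M)$.
\end{theo}

The whole difficulty is the upper bound for $Z_k$, and there are two new ingredients. Consider the space of sections vanishing at some of the random points. First, we show that its Bergman potential is very singular only with superexponentially small probability (cf. Section 2). Second, we show that a Demailly regularization of this potential hardly changes when one point is removed. Hadamard's inequality then bounds the determinant from below in terms of a single potential, which carries a bounded amount of information (cf. Section 3). The passage from such a bound to a mean field limit is in the spirit of the nonlinear large deviations of Chatterjee-Dembo [CD] and Austin [Au].

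In Section 1 we compare the quantized and the classical weighted energy. Section 2 contains the integrability estimate. In Section 3 we estimate the mean energy and derive the large deviation bounds. These three sections hold for any big and semiample line bundle. Theorems \ref{main1}--\ref{main3} are proved in Section 4.

\section{A version of the quantized energy}

In Sections 1--3, $Y$ is a projective manifold of dimension $n$ with a holomorphic action of a compact torus $T$, and $L$ is a big and semiample $T$-linearized $\mathbb Q$-line bundle. The integers $k,m$ are multiples of a fixed $k_0$ such that $k_0L$ is globally generated. We fix the following $T$-invariant data: a smooth metric on $L$ with curvature $\omega\ge0$, a smooth volume form $dV$ of mass one, and a probability measure $\nu$ with density in $L^q(dV)$ for some $q>1$. The symbol $\eps_k$ denotes positive sequences tending to zero which depend only on the fixed data. Constants never depend on $k$.

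For probability measures, $\Ent(\mu|\nu)=\int\log\frac{d\mu}{d\nu}\,d\mu\in[0,\infty]$. We often use
\begin{equation}\label{ent}
\int f\,d\mu\le\Ent(\mu|\nu)+\log\int e^f d\nu .
\end{equation}
Taking $f=(q-1)\sum_i\log\frac{d\nu}{dV}(x_i)$ on $Y^j$ gives
\begin{equation}\label{ent2}
\Ent(\mu|dV^j)\le C\big(\Ent(\mu|\nu^j)+j\big).
\end{equation}
By [Ti], there are $\alpha,C>0$ such that every $\omega$-psh function $\psi$ satisfies
\begin{equation}\label{skoda}
\int e^{\alpha(\sup\psi-\psi)}dV\le C.
\end{equation}

Let $\mathcal H$ be the set of smooth $T$-invariant functions $u$ with $\omega_u=\omega+\ddb u\ge0$. The linearization determines a moment map $\mm_u:Y\to\mathfrak t^*$. Its image is a polytope independent of $u$, which contains $\lambda/k$ for each weight $\lambda$ of $V_k=H^0(Y,kL)$. Fix a smooth function $v>0$ on $\mathfrak t^*$ with $\int v(\mm_0)\omega^n=\int\omega^n$. As in [Zhu] and [BW], $\MA_v(u)=v(\mm_u)\omega_u^n/\int\omega^n$ is a probability measure, and we set
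\begin{equation}\label{energy}
E(u)=\int_0^1\!\!\int u\,\MA_v(tu)\,dt,\qquad
E^*(\mu)=\sup_{u\in\mathcal H}\Big(E(u)-\int u\,d\mu\Big)\ge0 .
\end{equation}
Then $E(u+c)=E(u)+c$. We put $F_\gamma=\Ent(\cdot|\nu)-\gamma E^*$, and $F_\gamma=+\infty$ where the entropy is infinite.

For $u\le0$, the integral $e(u)=\int|u|\,\omega_u^n$ is at most $-CE(u)$. The Moser-Trudinger inequality of [DGL] for big classes states that
$\int\exp(c\,e(u)^{-1/n}|u|^{1+1/n})\,dV\le C$ when $\sup u=-1$. By Young's inequality, for every $p>0$,
\begin{equation}\label{MT}
\log\int e^{-pu}dV\le C_p(1-E(u)),\qquad u\in\mathcal H,\ u\le0 .
\end{equation}

Fix positive integers $r_{k,\lambda}$ such that $r_{k,\lambda}/(r_kv(\lambda/k))\to1$ uniformly in $\lambda$, for some numbers $r_k$ with $\log r_k=O(\log k)$. Put $N=\sum_\lambda r_{k,\lambda}\dim V_{k,\lambda}$. For a bounded $T$-invariant function $\phi$, define the Hermitian form $H_\phi(\sigma)=\int|\sigma|^2e^{-k\phi}dV$ on $V_k$. For any $T$-invariant positive Hermitian form $H$ with orthonormal basis $(\sigma_a)$, let
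\[
E_k(H)=-\frac1{kN}\sum_\lambda r_{k,\lambda}\log\det(H/H_0)|_{V_{k,\lambda}},\qquad
\FS(H)=\frac1k\log\sum_a|\sigma_a|^2\in\mathcal H .
\]
We abbreviate $E_k(\phi)=E_k(H_\phi)$. The mean value inequality on balls of radius $1/k$ gives $\sup|\sigma|^2e^{-ku}\le C_uk^{2n}H_u(\sigma)$ for $u\in\mathcal H$. Together with global generation, it gives $-C\le\FS(H_0)\le\eps_k$.

\begin{lem}\label{quant}
(i) $E_k(u)\to E(u)$ for each $u\in\mathcal H$.

(ii) For every $T$-invariant $H$, with $u=\FS(H)$,
\[
E_k(H)\le E(u)+\eps_k(1+\|u\|_\infty).
\]
\end{lem}

\begin{proof}
(i) This is essentially in [BW]. Let $\sigma\in V_{k,\lambda}$, $\xi\in\mathfrak t$ and $f=\langle\mm_u-\lambda/k,\xi\rangle$. The derivative of $|\sigma|^2e^{-ku}$ along $J\xi$ is a fixed nonzero multiple of $kf|\sigma|^2e^{-ku}$. Multiplying by $f$ and integrating by parts, we get
\begin{equation}\label{conc}
\int|\mm_u-\lambda/k|^2|\sigma|^2e^{-ku}dV\le C_uk^{-1}H_u(\sigma).
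\end{equation}
Let $B_\lambda=\sum_a|\sigma_a|^2e^{-ku}$, summed over an $H_u$-orthonormal basis of $V_{k,\lambda}$. By [BBW], $(\dim V_k)^{-1}\sum_\lambda B_\lambda\,dV$ converges weakly to $\omega_u^n/\int\omega^n$. By (\ref{conc}), inserting the factors $v(\lambda/k)$ multiplies the limit by $v(\mm_u)$. So $N^{-1}\sum_\lambda r_{k,\lambda}B_\lambda\,dV\to\MA_v(u)$. The integral of $u$ against the corresponding measure for $tu$ is $\frac d{dt}E_k(tu)$, and (i) follows by dominated convergence.

(ii) We use the Chebyshev transform of Witt Nystr\"om [WN]. Fix coordinates $z$ and a trivialization of $k_0L$ at a point. Let $\Gamma_k$ be the set of pairs $y=(\lambda,\beta)$ for which some $\sigma\in V_{k,\lambda}$ is $z^\beta$ plus lexicographically higher terms. Call such a section monic for $y$. The sets $\Gamma_k$ form a graded semigroup, $\#\Gamma_k=\dim V_k$, and $\Gamma_k/k$ equidistributes in a compact convex set $\Delta$ [KK]. So $N^{-1}\sum_{y\in\Gamma_k}r_{k,\lambda}\delta_{y/k}$ converges to a probability measure $\varrho$ which gives no mass to the relative boundary of $\Delta$.

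Let $c_H(y)$ and $c_u(y)$ be the infima of $\frac1k\log H(\sigma)$ and of $\frac1k\log\sup|\sigma|^2e^{-ku}$ over monic $\sigma$. By the Gram-Schmidt process,
\begin{equation}\label{GS}
E_k(H)=-\frac1N\sum_{y\in\Gamma_k}r_{k,\lambda}\big(c_H(y)-c_{H_0}(y)\big).
\end{equation}
The function $kc_u$ is subadditive on the semigroup, and $c_u$ is bounded below by the Cauchy estimates. We apply [WN, Theorem 3.1] in the lattice generated by the semigroup. It gives a convex function $c[u]$ on the relative interior of $\Delta$ such that $c_u(y)\ge c[u](y/k)$, and the difference tends to zero when $y/k$ stays in a compact subset. Clearly $|c_u-c_0|$ and $|c[u]-c[0]|$ are at most $\|u\|_\infty$. Applying (\ref{GS}) to $H_u$ for a fixed $u$ and using (i), we obtain
\[
E(u)=-\int_\Delta(c[u]-c[0])\,d\varrho,\qquad u\in\mathcal H.
\]

Now let $u=\FS(H)$. Then $c_H\ge c_u$ and $c_{H_0}\le c_0$. Fix a compact convex subset $\Delta'$ of the relative interior. For $y/k\in\Delta'$ we have $c_u-c_0\ge c[u]-c[0]-o(1)$, uniformly in $u$. By convexity, $c[u]$ is Lipschitz on $\Delta'$ with constant $C_{\Delta'}(1+\|u\|_\infty)$. Outside $\Delta'$ we use $c_u-c_0\ge-\|u\|_\infty$. Thus (\ref{GS}) gives
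\[
E_k(H)\le E(u)+\big(2\varrho(\Delta\setminus\Delta')+o(1)\big)(1+\|u\|_\infty),
\]
where $o(1)$ depends only on $\Delta'$ and $k$. Letting $\Delta'$ exhaust the interior proves (ii).
\end{proof}

\begin{lem}\label{conseq}
Let $\phi$ be bounded and $T$-invariant. For every probability measure $\mu$,
\begin{equation}\label{c1}
E_k(\phi)-\int\phi\,d\mu\le E^*(\mu)+\eps_k\big(1+\|\phi\|_\infty+\Ent(\mu|dV)\big).
\end{equation}
If $\phi\le0$ and $k\ge2m$, then
\begin{equation}\label{c2}
\log\int e^{-m\phi}dV\le C_m\big(1-E_k(\phi)+\eps_k\|\phi\|_\infty\big).
\end{equation}
\end{lem}

\begin{proof}
The function $u=\FS(H_\phi)$ satisfies $\inf\phi-C\le u\le\sup\phi+\eps_k$ and $\int e^{k(u-\phi)}dV=\dim V_k$. By (\ref{ent}), $\int(u-\phi)\,d\mu\le\frac1k(\Ent(\mu|dV)+\log\dim V_k)$. So (\ref{c1}) follows from Lemma \ref{quant}(ii). By H\"older's inequality,
\[
\int e^{-m\phi}dV\le(\dim V_k)^{m/k}\Big(\int e^{-2mu}dV\Big)^{1/2}.
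\]
Now (\ref{MT}) and Lemma \ref{quant}(ii) give (\ref{c2}).
\end{proof}

Next we record Demailly's regularization [De] in the form that we need. For a $T$-invariant $\omega$-psh function $\psi\le1$, put $t_m(\psi)=\frac1m\log^+\int e^{-m\psi}dV$.

\begin{lem}\label{reg}
There are numbers $\kappa_m\to0$ with the following property. For each $m$, one can associate to every such $\psi$ with $t_m(\psi)<\infty$ a smooth $T$-invariant function $\hat\psi$ and a number $\Lambda(\psi)$ so that:
\begin{enumerate}
\item[(i)] $\psi\le\hat\psi\le\sup\psi+\kappa_m$ and $\frac1m\log\int e^{m(\hat\psi-\psi)}dV\le\kappa_m$.
\item[(ii)] $-C_m\le\Lambda(\psi)\le C_m(1+t_m(\psi))$, and if $\psi\le\psi'$ then
$0\le\hat\psi'-\hat\psi\le\Lambda(\psi)-\Lambda(\psi')$.
\item[(iii)] For each integer $\tau\ge0$ there is a set $\mathcal N_\tau$ of at most $e^{C_m(1+\tau)}$ smooth $T$-invariant functions, with values in $[-\tau-C_m,C_m]$, such that if $t_m(\psi)\le\tau$ then $\hat\psi\le\Phi\le\hat\psi+\frac1m$ for some $\Phi\in\mathcal N_\tau$.
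\end{enumerate}
\end{lem}

\begin{proof}
Fix a sufficiently ample $T$-linearized line bundle $A$ with an invariant metric. On $H^0(Y,mL+A)$, of dimension $d_m=O(m^n)$, let $G_\psi(\sigma)=\int|\sigma|^2e^{-m\psi}dV$. For an orthonormal basis $(\sigma_a)$ put
\[
\hat\psi=\frac1m\log\sum_a|\sigma_a|^2+\frac{C_0}m,\qquad\Lambda(\psi)=\frac1m\log\det(G_\psi/G_0).
\]
The Ohsawa-Takegoshi theorem gives $\psi\le\hat\psi$ for a constant $C_0$ independent of $m$ and $\psi$. The upper bound in (i) follows from the mean value inequality, and $\int e^{m(\hat\psi-\psi)}dV=e^{C_0}d_m$. We also have
\begin{equation}\label{G}
e^{-m}G_0\le G_\psi\le C_me^{mt_m(\psi)}G_0,
\end{equation}
which bounds $\Lambda$ and $\hat\psi$. If $\psi\le\psi'$, all eigenvalues of $G_\psi/G_{\psi'}$ are at least one. The largest is therefore at most the determinant, which proves (ii).

For (iii), take a maximal family of forms $G_{\psi_*}$ with $t_m(\psi_*)\le\tau$ whose mutual distances, in the operator norm defined by $G_0$, are at least $\frac14e^{-m}$. By (\ref{G}) it has at most $e^{C_m(1+\tau)}$ members. Every $G_\psi$ with $t_m(\psi)\le\tau$ lies between $e^{-1/2}G_{\psi_*}$ and $e^{1/2}G_{\psi_*}$ for one of them. Take $\Phi=\hat\psi_*+\frac1{2m}$.
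\end{proof}

The last lemma of this section is standard (cf. [BBEGZ]).

\begin{lem}\label{cont}
$E^*$ is finite and weakly continuous on $\{\mu:\Ent(\mu|\nu)\le R\}$ for each $R$.
\end{lem}

\begin{proof}
By (\ref{ent2}) we may replace $\nu$ by $dV$. In (\ref{energy}) normalize $\sup u=0$. Then $-\int u\,d\mu\le C_R$ by (\ref{ent}) and (\ref{skoda}), so we may also assume $E(u)\ge-C_R$. These functions form a relatively compact subset of $L^1$, on which $\int e^{-pu}dV$ is bounded for each $p$ by (\ref{MT}). So, given $p$, there are finitely many of them, $u_1,\dots,u_l$, such that each $u$ satisfies $\int e^{p|u-u_i|}dV\le2$ for some $i$. By (\ref{ent}), $\int|u-u_i|\,d\mu\le(R+1)/p$. Hence $E^*$ is a uniform limit of maxima of finitely many continuous affine functions.
\end{proof}

\section{An integrability estimate for Bergman potentials}

Let $(V_b)$ be the list in which $V_{k,\lambda}$ appears $r_{k,\lambda}$ times. Define $P_k$ and $Z_k$ by (\ref{P}) with $H_0$-orthonormal bases. Put $\VV=\bigoplus_bV_b$, so that $\dim\VV=N$. For $\sigma=(\sigma_b)\in\VV$, the pointwise norm $|\sigma|^2=\sum_b|\sigma_b|^2$ is a $T$-invariant function. A $T$-invariant form $H$ on $V_k$ induces a form on $\VV$, and
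\begin{equation}\label{det}
\det(H/H_0)|_\VV=e^{-kNE_k(H)}.
\end{equation}
For a nonzero subspace $W\subset\VV$ with $H$-orthonormal basis $(\sigma_a)$, let
\[
\psi_{W,H}=\frac1k\log\sum_a|\sigma_a|^2,\qquad\psi_W=\psi_{W,H_0}.
\]
This function is $T$-invariant and $\omega$-psh. It increases with $W$ and decreases with $H|_W$. Since $\int e^{k\psi_W}dV=\dim W$, we have
\begin{equation}\label{berg}
|\sigma|^2\le e^{k\psi_W}H_0(\sigma)\quad(\sigma\in W),\qquad0\le\sup\psi_W\le\eps_k .
\end{equation}

We write $P_k$ as the mean of a single determinant. Let $\zeta_{ib}$ be independent standard complex Gaussian variables. For $x\in Y^N$ define linear forms on $\VV$ by
\[
e_i(\sigma)=\sum_b\zeta_{ib}\,\sigma_b(x_i),\qquad1\le i\le N,
\]
using any unit vector to identify the fibre of $kL$ at $x_i$ with $\mathbb C$. In the Laplace expansion of $e_1\wedge\dots\wedge e_N$ along the blocks, the monomials in $\zeta$ are orthonormal. Hence
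\begin{equation}\label{gauss}
P_k(x)=\EE_\zeta\|e_1\wedge\dots\wedge e_N\|^2_{H_0}.
\end{equation}
Let $\PP_0$ be the product of $dV^N$ and the law of $\zeta$. Since $P_k\not\equiv0$, the $e_i$ are linearly independent $\PP_0$-almost surely. For a proper subset $I$ of $\{1,\dots,N\}$ put $W_I=\bigcap_{i\in I}\ker e_i$ and $\psi_I=\psi_{W_I}$. Write $[j]=\{1,\dots,j\}$. For any $H$,
\begin{equation}\label{chain}
\frac1k\log\|e_1\wedge\dots\wedge e_j\|_H^2=\sum_{i\le j}q_i^H,\qquad
q_i^H:=\frac1k\log\big\|e_i|_{W_{[i-1]}}\big\|_H^2 .
\end{equation}
For fixed $W$ and $x_i$, the variable $Q=\|e_i|_W\|_H^2$ is $B=e^{k\psi_{W,H}(x_i)}$ times a convex combination of squared moduli of standard complex Gaussians. By Jensen's inequality, averaging over $(\zeta_{ib})_b$,
\begin{equation}\label{Q}
\EE Q=B,\qquad\EE\log Q\ge\log B-1,\qquad\EE Q^{-t}\le2B^{-t}\quad(0\le t\le\tfrac12).
\end{equation}

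The next lemma says that the sections through the random points are unlikely to lie below a potential of very negative energy.

\begin{lem}\label{event}
There is $C$ such that for $k\ge2\alpha$, $j<N$ and every bounded $T$-invariant function $\Phi$,
\[
\PP_0(\psi_{[j]}\le\Phi\ \text{on }Y)\le C^Ne^{\alpha NE_k(\Phi)/2}.
\]
\end{lem}

\begin{proof}
Let $H=H_\Phi$ and $W=W_{[j]}$, and put
\[
\xi_i=\sup_Y\psi_{W_{[i-1]},H}-q_i^H+q_i^{H_0}.
\]
Condition on the first $i-1$ points and their Gaussians. By the Cauchy-Schwarz inequality, (\ref{Q}), (\ref{skoda}) and (\ref{berg}), the conditional expectation of $e^{\alpha\xi_i/2}$ is at most a constant $C\ge1$. So $\EE_0\exp(\frac\alpha2\sum_{i\le j}\xi_i)\le C^N$.

Suppose that $\psi_W\le\Phi$. Then $H\le H_0$ on $W$ by (\ref{berg}). Thus for $i\le j$,
\[
\sup\psi_{W_{[i-1]},H}\ge\sup\psi_{W,H}\ge\sup\psi_W\ge0 .
\]
Also $e_1\wedge\dots\wedge e_j$ generates $\det(\VV/W)^*$. By (\ref{det}),
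\[
\frac{\|e_1\wedge\dots\wedge e_j\|^2_H}{\|e_1\wedge\dots\wedge e_j\|^2_{H_0}}
=\frac{\det(H/H_0)|_W}{\det(H/H_0)|_\VV}\le e^{kNE_k(\Phi)}.
\]
By (\ref{chain}) we get $\sum_{i\le j}\xi_i\ge-NE_k(\Phi)$. The lemma follows from Markov's inequality.
\end{proof}

\begin{prop}\label{depth}
For each $p>0$ there is $C_p$ such that the following holds for large $k$. For every $j<N$ and every joint law $\PP$ of $(x,\zeta)$,
\[
\EE\log^+\int_Ye^{-p\psi_{[j]}}dV\le C_p\Big(1+\frac1N\Ent(\PP|\PP_0)\Big).
\]
\end{prop}

\begin{proof}
We may increase $p$ and assume that it is a multiple of $k_0$. Let $m=8p$ and $\psi=\psi_{[j]}$. Constants in this proof depend on $p$. For an integer $\tau\ge0$, let $\mathcal B_\tau$ be the event
\[
\int_{\{\psi\le-\tau\}}dV\ge e^{-2p\tau}.
\]
On this event, $\psi'=\max(\psi,-\tau)$ satisfies $\int e^{-4p\psi'}dV\ge e^{2p\tau}$ and $t_m(\psi')\le\tau$. Lemma \ref{reg} gives $\Phi\in\mathcal N_\tau$ with $\psi\le\psi'\le\Phi$ and $\int e^{m(\Phi-\psi')}dV\le C$. By the Cauchy-Schwarz inequality,
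\[
e^{2p\tau}\le C\Big(\int e^{-m\Phi}dV\Big)^{1/2}.
\]
Apply (\ref{c2}) to $\Phi-C_m$. Since $\|\Phi\|_\infty\le\tau+C_m$, we obtain $E_k(\Phi)\le C-c\tau$, for $k$ large independently of $\tau$. Summing Lemma \ref{event} over the elements of $\mathcal N_\tau$ which satisfy this bound, we find
\[
\PP_0(\mathcal B_\tau)\le e^{C(1+\tau)}e^{CN-c\alpha N\tau/2}\le e^{C'N-c'N\tau}.
\]
Let $\tau^*$ be the largest $\tau$ for which $\mathcal B_\tau$ occurs, or $0$ if there is none. Then $\EE_0e^{c'N\tau^*/2}\le e^{CN}$, so (\ref{ent}) gives $\EE\tau^*\le C(1+\frac1N\Ent(\PP|\PP_0))$. Finally, $\int e^{-p\psi}dV\le Ce^{p\tau^*}$ by the definition of $\tau^*$.
\end{proof}

\section{Estimate for the mean energy}

Put $U_k=-\frac1{kN}\log P_k$, so that $P_k^{-\gamma/k}=e^{\gamma NU_k}$. A lower bound for $U_k$ is immediate. Let $u\in\mathcal H$. By (\ref{gauss}), (\ref{det}), Hadamard's inequality and (\ref{Q}),
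\[
P_k(x)\le e^{-kNE_k(u)}\prod_ie^{k\psi_{\VV,H_u}(x_i)}.
\]
Since $\psi_{\VV,H_u}\le u+o(1)$, Lemma \ref{quant}(i) gives, uniformly in $x$,
\begin{equation}\label{lower}
U_k(x)\ge E(u)-\int u\,d\bd(x)-o(1).
\end{equation}
No pointwise converse is possible, since $U_k$ is infinite on a subvariety. The following converse in the mean is the main estimate of the paper.

\begin{theo}\label{mean}
For every $\eps>0$ the following holds for large $k$. Let $\mu$ be a symmetric probability measure on $Y^N$ with $D=\frac1N\Ent(\mu|\nu^N)<\infty$. Then $\mu=\sum_ap_a\mu_a$ is a countable convex combination of probability measures whose means $\bar\mu_a=\int\bd(x)\,d\mu_a(x)$ satisfy
\begin{align}
\sum_ap_a\Ent(\bar\mu_a|\nu)&\le D+\eps(1+D),\label{m1}\\
\int U_k\,d\mu&\le\sum_ap_aE^*(\bar\mu_a)+\eps(1+D).\label{m2}
\end{align}
\end{theo}

\begin{proof}
Let $x$ have law $\mu$ and be independent of $\zeta$. The pairs $(x_i,(\zeta_{ib})_b)$ are exchangeable. Put $D'=\frac1N\Ent(\mu|dV^N)$, which is at most $C(1+D)$ by (\ref{ent2}). Let $D_i\ge0$ be the expected entropy, relative to $dV$, of the conditional law of $x_i$ given $x_1,\dots,x_{i-1}$. The chain rule gives $\sum_iD_i=ND'$. By symmetry and convexity of the entropy, $D_i$ is nondecreasing. So
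\begin{equation}\label{Dj}
D_j\le\frac{ND'}{N-j+1}.
\end{equation}
Let $A_i=\EE q_i^{H_0}$. By (\ref{gauss}), (\ref{chain}) and (\ref{Q}),
\begin{equation}\label{start}
\int U_k\,d\mu\le-\frac1N\sum_{i=1}^NA_i,\qquad
\EE\psi_{[i-1]}(x_i)-\frac1k\le A_i\le\EE\psi_{[i-1]}(x_i).
\end{equation}

\emph{Step 1: the last points.} Let $p=1/\eps$. Apply (\ref{ent}) to the conditional law of $x_i$, and then Proposition \ref{depth}. This gives
\[
-A_i\le\eps D_i+C'_\eps(1+D').
\]
In particular each $A_i$ is finite. Fix $0<\eta<\frac14$ with $2\eta C_\eps'\le\eps$. Then
\begin{equation}\label{tail}
-\frac1N\sum_{i>j}A_i\le2\eps(1+D')\qquad\text{if }j\ge(1-2\eta)N.
\end{equation}
Next fix $m$ with $\frac1{\eta m}+\frac1m+\kappa_m\le\eps$. From now on $C_\eps$ denotes constants depending on $\eps,\eta,m$.

\emph{Step 2: a stable number of points.} By Proposition \ref{depth},
\begin{equation}\label{tm}
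\EE\,t_m(\psi_{[j]})\le C_\eps(1+D')\qquad(j<N).
\end{equation}
Hence $\hat\psi_I$ and $\Lambda(\psi_I)$ are defined almost surely. By Lemma \ref{reg}(ii), $\Lambda_j=\EE\Lambda(\psi_{[j]})$ is nondecreasing in $j$ and $|\Lambda_j|\le C_\eps(1+D')$. So for large $k$ there is $j\in[(1-2\eta)N,(1-\eta)N]$ with
\begin{equation}\label{pigeon}
\Lambda_j-\Lambda_{j-1}\le C_\eps N^{-1}(1+D')\le\eps(1+D').
\end{equation}
Fix this $j$. Let $\tau=\lceil t_m(\psi_{[j]})\rceil$, and let $\Phi$ be the first element of $\mathcal N_\tau$ with $\hat\psi_{[j]}\le\Phi\le\hat\psi_{[j]}+\frac1m$. For $i\le j$ put
\[
\Delta_i=\Lambda(\psi_{[j]})-\Lambda(\psi_{[j]\setminus i}).
\]
Exchangeability and Lemma \ref{reg} give
\begin{equation}\label{out}
\EE\Delta_i=\Lambda_j-\Lambda_{j-1},\qquad
\psi_{[j]\setminus i}\le\Phi+\Delta_i,\qquad
\Phi\le\hat\psi_{[j]\setminus i}+\frac1m .
\end{equation}

\emph{Step 3: Hadamard's inequality.} For $i\le j$, choose an $H_0$-unit vector $\sigma_i\in W_{[j]\setminus i}$ at which $|e_i|$ is maximal. By exchangeability, $\EE\frac1k\log|e_i(\sigma_i)|^2=A_j$. Let $\sigma_{j+1},\dots,\sigma_N$ be an $H_0$-orthonormal basis of $W_{[j]}$. The matrix $(e_i(\sigma_l))_{i,l\le j}$ is diagonal, so
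\[
\|\sigma_1\wedge\dots\wedge\sigma_N\|^2_{H_0}=\frac{\prod_{i\le j}|e_i(\sigma_i)|^2}{\|e_1\wedge\dots\wedge e_j\|_{H_0}^2}.
\]
By (\ref{berg}) and (\ref{out}), $H_\Phi(\sigma_i)\le e^{k\Delta_i}$ for $i\le j$, and $H_\Phi(\sigma_i)\le1$ for $i>j$. Hadamard's inequality for $H_\Phi$ and (\ref{det}) give
\[
\frac1k\log\|\sigma_1\wedge\dots\wedge\sigma_N\|^2_{H_0}\le NE_k(\Phi)+\sum_{i\le j}\Delta_i .
\]
Taking expectations and using (\ref{chain}) and (\ref{pigeon}), we obtain
\begin{equation}\label{had}
\frac jNA_j-\frac1N\sum_{i\le j}A_i\le\EE E_k(\Phi)+\eps(1+D').
\end{equation}

We now compare $A_j$ with the values of $\Phi$ at the points. For $i\le j$, use (\ref{out}) and exchangeability, and then (\ref{ent}) for the conditional law of $x_j$ together with Lemma \ref{reg}(i):
\[
\EE\Phi(x_i)\le\EE\hat\psi_{[j-1]}(x_j)+\frac1m\le\EE\psi_{[j-1]}(x_j)+\frac{D_j}m+\kappa_m+\frac1m .
\]
By (\ref{Dj}), $D_j\le D'/\eta$. So $\EE\Phi(x_i)\le A_j+2\eps(1+D')$ for large $k$. For $i>j$ we simply have $\Phi(x_i)\le\eps_k+\kappa_m+\frac1m\le2\eps$. Therefore
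\[
\EE\int\Phi\,d\bd(x)\le\frac jNA_j+2\eps(1+D').
\]
Combining this with (\ref{start}), (\ref{tail}) and (\ref{had}) gives
\begin{equation}\label{key}
\int U_k\,d\mu\le\EE\Big[E_k(\Phi)-\int\Phi\,d\bd(x)\Big]+5\eps(1+D').
\end{equation}

\emph{Step 4: conditioning on $\Phi$.} Let $p_a$ be the law of the discrete variable $a=(\tau,\Phi)$, and let $\mu_a$ be the conditional law of $x$. Comparing $p_a$ with the weights $2^{-\tau-1}/\#\mathcal N_\tau$, and using (\ref{tm}), we get
\[
S:=-\sum_ap_a\log p_a\le C_\eps(1+\EE\tau)\le C_\eps(1+D').
\]
Likewise $\EE\|\Phi\|_\infty\le C_\eps(1+D')$. Since $p_a\mu_a\le\mu$, we have $\sum_ap_a\Ent(\mu_a|\nu^N)\le ND+S$. By superadditivity and convexity of the entropy, $N\Ent(\bar\mu_a|\nu)\le\Ent(\mu_a|\nu^N)$. This proves (\ref{m1}) for large $k$.

Given $a$, the conditional expectation of $\int\Phi\,d\bd(x)$ is $\int\Phi\,d\bar\mu_a$. By (\ref{c1}), (\ref{ent2}) and (\ref{m1}), the expectation in (\ref{key}) is at most
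\[
\sum_ap_aE^*(\bar\mu_a)+\eps_kC_\eps(1+D).
\]
This proves (\ref{m2}) with $C\eps$ in place of $\eps$, where $C$ does not depend on $\eps$.
\end{proof}

We turn to the large deviation bounds. The space of probability measures on $Y$ is compact and metrizable in the weak topology.

\begin{theo}\label{LDP}
Let $\gamma>0$.

(i) Let $\mu$ be a probability measure on $Y$, and let $\mathcal A_k\subset Y^N$ satisfy $\mu^N(\mathcal A_k)\to1$. Then
\[
\liminf_{k\to\infty}\frac1N\log\int_{\mathcal A_k}P_k^{-\gamma/k}d\nu^N\ge-F_\gamma(\mu).
\]

(ii) Let $\mathcal C$ be a closed convex set of probability measures on which $F_{\gamma'}$ is bounded below for some $\gamma'>\gamma$. Then $F_\gamma$ is lower semicontinuous on $\mathcal C$, and for every closed $\mathcal S\subset\mathcal C$,
\[
\limsup_{k\to\infty}\frac1N\log\int_{\{\bd(x)\in\mathcal S\}}P_k^{-\gamma/k}d\nu^N\le-\inf_{\mathcal S}F_\gamma .
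\]
\end{theo}

\begin{proof}
(i) We may assume that $\Ent(\mu|\nu)<\infty$. Fix $u\in\mathcal H$ and $\eps>0$. By the law of large numbers, there is a subset of $\mathcal A_k$, whose $\mu^N$-measure tends to one, on which
\[
\int u\,d\bd(x)\le\int u\,d\mu+\eps,\qquad\frac1N\log\frac{d\mu^N}{d\nu^N}\le\Ent(\mu|\nu)+\eps .
\]
By (\ref{lower}), the lower limit is at least $\gamma(E(u)-\int u\,d\mu-\eps)-\Ent(\mu|\nu)-\eps$. Now let $\eps\to0$ and take the supremum over $u$.

(ii) Since $F_\gamma=\frac\gamma{\gamma'}F_{\gamma'}+(1-\frac\gamma{\gamma'})\Ent(\cdot|\nu)$, we have
\begin{equation}\label{coer}
\Ent(\cdot|\nu)\le C(F_\gamma+C)\qquad\text{on }\mathcal C .
\end{equation}
The entropy is lower semicontinuous, so Lemma \ref{cont} shows that $F_\gamma$ is lower semicontinuous on $\mathcal C$. Covering $\mathcal S$ by finitely many small closed convex neighbourhoods in $\mathcal C$, we may therefore assume that $\mathcal S$ is convex.

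For $R>0$ let $Z^R$ be the mass of $1_{\{\bd(x)\in\mathcal S\}}\min(P_k^{-\gamma/k},R)\,\nu^N$. If $Z^R>0$, let $\mu$ be the normalized measure. It is symmetric and has finite entropy $ND$, and
\[
\frac1N\log Z^R\le\gamma\int U_k\,d\mu-D.
\]
Apply Theorem \ref{mean} with $\eps<1/\gamma$. Each $\bar\mu_a$ lies in $\mathcal S$, since $\mathcal S$ is closed and convex. Define $\eps'$ by $1-\eps'=(1-\gamma\eps)/(1+\eps)$. Then (\ref{m1}) and (\ref{m2}) give
\[
\frac1N\log Z^R\le\sum_ap_a\Big[-F_\gamma(\bar\mu_a)+\eps'\big(1+\Ent(\bar\mu_a|\nu)\big)\Big].
\]
By (\ref{coer}), the right side is at most $-(1-C\eps')\inf_{\mathcal S}F_\gamma+C'\eps'$ when $\eps$ is small. This holds for large $k$ independently of $R$. Let $R\to\infty$, then $k\to\infty$, and then $\eps\to0$.
\end{proof}

\section{K\"ahler-Ricci solitons}

We return to a $\mathbb Q$-Fano variety $M$. Let $Y\to M$ be an $\Aut^0(M)$-equivariant resolution, let $L$ be the pull-back of $-K_M$, and take $v=e^\ell$. The klt condition says that $\nu$ has an $L^q$ density on $Y$ for some $q>1$. So Sections 1--3 apply.

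Every $T$-invariant $\omega$-psh function on $M$ is a decreasing limit of smooth ones [CGZ]. Hence $E^*$ is the weighted pluricomplex energy of [BW]. A $T$-invariant measure $\mu$ of finite entropy equals $\MA_v(u)$ for a potential $u$ of finite energy. Then $E^*(\mu)$ is comparable with Aubin's functional $J(u)$, and $F_1(\mu)$ is the modified K-energy of $u$ up to a constant. Averaging a measure over $T$ preserves $E^*$, and strictly decreases a finite entropy unless the measure is already invariant. If $M$ is smooth, the infimum of $F_1$ is also the infimum over smooth K\"ahler metrics. Indeed, for $u\in\mathcal H$ the normalized measure $e^{-u}\nu$ is the weighted volume form of such a metric [Zhu], and
\begin{equation}\label{dual}
-\inf F_\gamma=\sup_{u\in\mathcal H}\Big(\gamma E(u)+\log\int e^{-\gamma u}d\nu\Big).
\end{equation}

We use the following known facts. For (A) see [TZ1], [BW], [DS], [HL]. For (B) see [TZ1], [BW], [DR], [Da], [HL].

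\smallskip
\noindent(A) Let $0<s\le1$. A minimizer of $F_s$ has the form $\MA_v(u)=e^{-su}\nu$, where $u$ is a bounded $T$-invariant $\omega$-psh function and $\omega_u$ solves (\ref{path}). The solution is smooth if $M$ is smooth. It is unique for $s<1$, and unique up to $\Aut^0(M,X)$ for $s=1$.

\smallskip
\noindent(B) Suppose that a soliton with vector field $X$ exists. Then $\Aut^0(M,X)$ is the complexification $G$ of $K$, and some soliton is $K$-invariant. The modified K-energy is coercive modulo $G$: there are $c,C>0$ such that for all $\mu$ of finite entropy,
\begin{equation}\label{proper}
F_1(\mu)\ge c\inf_{g\in G}E^*(g_*\mu)-C .
\end{equation}

We first strengthen the convergence of the one point distribution.

\begin{prop}\label{density}
Let $0<s\le1$ and $s<\delta_X$. Suppose that $F_s$ has a unique minimizer $\mu_s=e^{-su}\nu$. Let $\rho_k\nu$ be the law of one point under the Gibbs measure with $\gamma=s$. Then $-\frac1s\log\rho_k\to u$ in $L^1(\nu)$.
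\end{prop}

\begin{proof}
By Theorem \ref{LDP}, $\frac1N\log Z_k(\gamma)\to-\inf F_\gamma$ for $\gamma<\delta_X$, and $\rho_k\nu\to\mu_s$ weakly. Let $ND$ be the entropy of the Gibbs measure, so that $D=s\EE U_k-\frac1N\log Z_k(s)$. For small $t>0$, let $\mu_{s+t}$ minimize $F_{s+t}$. Jensen's inequality gives $tN\EE U_k\le\log Z_k(s+t)-\log Z_k(s)$, and so
\[
\limsup_{k\to\infty}\EE U_k\le t^{-1}(\inf F_s-\inf F_{s+t})\le E^*(\mu_{s+t}).
\]
As $t\to0$, the measures $\mu_{s+t}$ have bounded entropy by (\ref{coer}), and their limit points minimize $F_s$. By Lemma \ref{cont}, $E^*(\mu_{s+t})\to E^*(\mu_s)$. Thus
\[
\limsup\Ent(\rho_k\nu|\nu)\le\limsup D\le\Ent(\mu_s|\nu).
\]
In particular the $\rho_k$ are uniformly integrable, so $\int u\rho_k\,d\nu\to\int u\,d\mu_s$. It follows that $\Ent(\rho_k\nu|\mu_s)\to0$. By Pinsker's inequality, $\rho_k\to e^{-su}$ in $L^1(\nu)$.

It remains to show that $\rho_k\ge c>0$. Fix $x'=(x_1,\dots,x_{N-1})$ with $P_k(x',\cdot)\not\equiv0$. Put $w(\zeta)=\|e_1\wedge\dots\wedge e_{N-1}\|^2_{H_0}$, and let $\tilde\EE$ denote expectation for the Gaussian law multiplied by $w/\EE_\zeta w$. By (\ref{gauss}) and (\ref{Q}), $P_k(x',\cdot)$ is proportional to
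\[
e^{k\Psi}:=\tilde\EE\,e^{k\psi_{[N-1]}},\qquad\text{and}\qquad\tilde\EE\,\psi_{[N-1]}\le\Psi\le1 .
\]
The function $w$ is a nonnegative Hermitian form in each vector $(\zeta_{ib})_b$. Such a form satisfies $\EE Q^2\le2(\EE Q)^2$. Iterating with Minkowski's inequality gives $\EE_\zeta w^2\le2^N(\EE_\zeta w)^2$, so the new law of $\zeta$ has entropy at most $N\log2$. Now let $x$ have the Gibbs law. The joint law of $(x,\zeta)$ then has entropy at most $CN$ relative to $\PP_0$. By H\"older's inequality and Proposition \ref{depth},
\[
\EE\log\int e^{-s\Psi}d\nu\le\EE\,\tilde\EE\log\int e^{-s\psi_{[N-1]}}d\nu\le C .
\]
Since $\rho_k=\EE[e^{-s\Psi}/\int e^{-s\Psi}d\nu]$, Jensen's inequality gives $\rho_k\ge e^{-s-C}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
For (1), apply Theorem \ref{LDP}(ii) with $\mathcal C$ the set of all probability measures. Apply Theorem \ref{LDP}(i) with $\mathcal A_k=\{\bd(x)\in\mathcal U\}$, where $\mathcal U$ is an open neighbourhood of $\mu$. These are the two large deviation bounds. The second one also covers $\gamma>\delta_X$, where $\inf F_\gamma=-\infty$.

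For (2), note that $\inf F_s$ decreases to $\inf F_1$ as $s$ increases to $1$, because $E^*\ge0$. With (1) this gives the formula for the infimum. If it is finite, then $\delta_X\ge1$. For $s<1$ the functional $F_s$ is then lower semicontinuous and attains its minimum. The minimizer is unique by (A), and (\ref{formula}) follows from Proposition \ref{density}.
\end{proof}

For Theorem \ref{main2} we examine the action of $G=K^{\mathbb C}$. Define a smooth function $u_g$ on $Y$ by $g^*\nu=e^{-u_g}\nu$, so that $g^*\omega=\omega_{u_g}$. Write $g=h\exp(J\xi)$ with $h\in K$ and $\xi\in\mathfrak k$. Then $u_g=u_{\exp(J\xi)}$. The function $t\mapsto u_{\exp(tJ\xi)}$ is convex, and strictly convex away from the zeros of $\xi$. Up to a constant factor, which we absorb in $\mm_K$, its derivative at $t=0$ is $\langle\mm_K,\xi\rangle$. For $\xi\ne0$ this function is nonconstant with mean zero. Hence
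\begin{equation}\label{ug}
u_g\ge\langle\mm_K,\xi\rangle,\qquad\sup u_g\ge c|\xi| .
\end{equation}
The derivative of $E(u_{\exp(tJ\xi)})$ is $\int\langle\mm_K,\xi\rangle\MA_v(0)$, which vanishes by hypothesis. So $E(u_g)=0$ and $E(g^*u+u_g)=E(u)$. Put $f_\mu(g)=\int u_g\,d\mu$. It follows that
\begin{equation}\label{shift}
E^*(g_*\mu)=E^*(\mu)+f_\mu(g),\qquad\Ent(g_*\mu|\nu)=\Ent(\mu|\nu)+f_\mu(g).
\end{equation}
In particular $F_1$ is $G$-invariant. For $\eta\ge0$ let
\[
\mathcal C_\eta=\Big\{\mu:\ \Big|\int\mm_K\,d\mu\Big|\le\eta\Big\}.
\]

\begin{lem}\label{slice}
(i) The $G$-orbit of a measure of finite entropy meets $\mathcal C_0$ in exactly one $K$-orbit.

(ii) If a soliton exists, then $F_{\gamma'}$ is bounded below on $\mathcal C_\eta$ for some $\gamma'>1$ and $\eta>0$.
\end{lem}

\begin{proof}
By (\ref{ug}), (\ref{skoda}), (\ref{ent}) and (\ref{ent2}),
\begin{equation}\label{KN}
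f_\mu(g)\ge c|\xi|-C(1+\Ent(\mu|\nu)).
\end{equation}
We have $f_\mu(g'g)=f_{g_*\mu}(g')+f_\mu(g)$. So $f_\mu$ is proper and strictly geodesically convex on $K\backslash G$, and $Kg$ is a critical point exactly when $g_*\mu\in\mathcal C_0$. This proves (i).

Let $\mu\in\mathcal C_\eta$. If $f_\mu(g)\le0$, then $|\xi|\le C_1(1+\Ent(\mu|\nu))$ by (\ref{KN}). Also $f_\mu(g)\ge-\eta|\xi|$ by (\ref{ug}). Thus $f_\mu\ge-C_1\eta(1+\Ent(\mu|\nu))$ on all of $G$. Choose $\eta$ with $C_1\eta=\frac12$. Then (\ref{proper}) and (\ref{shift}) give
\[
(1+\tfrac c2)\Ent(\mu|\nu)\ge(1+c)E^*(\mu)-C,
\]
where $c$ is now the constant of (\ref{proper}). Take $\gamma'=(1+c)/(1+\frac c2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
If $\mu\in\mathcal C_0$, then $\mu^N(\Omega_k)\to1$ by Chebyshev's inequality. So Theorem \ref{LDP}(i) gives
\begin{equation}\label{lowOmega}
\liminf\frac1N\log\int_{\Omega_k}P_k^{-\gamma/k}d\nu^N\ge-\inf_{\mathcal C_0}F_\gamma .
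\end{equation}
Suppose that (\ref{stable}) holds. Then $F_\gamma$ is bounded below on $\mathcal C_0$. Hence $F_1$ is lower semicontinuous on $\mathcal C_0$, and attains a finite minimum there since $\nu\in\mathcal C_0$. By Lemma \ref{slice}(i) and the $G$-invariance of $F_1$, this is a global minimum. By (A), a soliton exists.

Conversely, suppose that a soliton exists, and take $\gamma'$ and $\eta$ from Lemma \ref{slice}(ii). For any fixed $0<\eta'\le\eta$ and large $k$, we have $\bd(x)\in\mathcal C_{\eta'}$ on $\Omega_k$. So Theorem \ref{LDP}(ii) gives (\ref{stable}) for every $1<\gamma<\gamma'$. It also applies with $\gamma=1$ to $\mathcal S\cap\mathcal C_{\eta'}$, for any closed set $\mathcal S$. Letting $\eta'\to0$ and using lower semicontinuity, we obtain
\begin{equation}\label{upOmega}
\limsup\frac1N\log\int_{\Omega_k\cap\{\bd(x)\in\mathcal S\}}P_k^{-1/k}d\nu^N\le-\inf_{\mathcal S\cap\mathcal C_0}F_1 .
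\end{equation}

We claim that $F_1$ has only one minimizer on $\mathcal C_0$. As above, such minimizers come from solitons. By (A) and (B), they lie in the $G$-orbit of a $K$-invariant measure $\mu$. The function $f_\mu$ is invariant under right multiplication by $K$, so its unique critical point $Kg$ is fixed by $K$. Thus $g$ normalizes $K$, and $\mu_1=g_*\mu$ is $K$-invariant. The claim follows from Lemma \ref{slice}(i).

By (\ref{lowOmega}) and (\ref{upOmega}), every closed set not containing $\mu_1$ has exponentially small probability. Finally $\mu_1=\MA_v(u)=e^{-u}\nu$ for a soliton $\omega_u$, and $\Ric(\mu_1)=\omega_u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main3}]
Write $\delta_0$ for $\delta_X$ with $X=0$. Theorem \ref{main1}(1) gives $\liminf\gamma_k\ge\delta_0$. On the other hand, $\gamma_k$ is at most the threshold $\delta_k(M)$ of basis type divisors, by the proof of [FO, Theorem 2.5], and $\delta_k(M)\to\delta(M)$ by [BJ]. So
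\[
\delta_0\le\liminf\gamma_k\le\limsup\gamma_k\le\delta(M).
\]
If $M$ is smooth, then (\ref{dual}) identifies $\delta_0$ with the optimal Moser-Trudinger exponent. This equals $\delta(M)$ by [Zha], so $\gamma_k\to\delta(M)$.

In general, uniform Gibbs stability gives $\delta(M)>1$, and hence K-stability [FO], [BJ]. Conversely, a K-stable $\mathbb Q$-Fano variety has trivial $\Aut^0(M)$ and admits a K\"ahler-Einstein metric [LXZ], [LTW]. Then (\ref{proper}) gives $\delta_0>1$, so $M$ is uniformly Gibbs stable. The minimizer of $F_1$ is unique by (A). The two convergence statements follow from Theorem \ref{main1}(1) and Proposition \ref{density}.
\end{proof}

\begin{rem}
Theorem \ref{LDP} also applies to klt log Fano pairs, through a log resolution. Our estimates determine $\gamma_k$ only up to $o(1)$. They do not decide whether $\gamma_k>1$ can hold for all large $k$ when $\delta(M)=1$. This is why Theorem \ref{main3} is stated for the uniform version of Gibbs stability.
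\end{rem}

\end{document}
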